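# Rational Equivalence Relations Have Regular Cross-Sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study *rational equivalences*, the equivalence relations on finite words that are recognized by nondeterministic automata with two asynchronous heads. As our main result, we prove that every rational equivalence has a *regular cross-section*, that is, a regular language with exactly one word in each class. This answers a question of Johnson from 1985, and shows that rational equivalences are exactly the kernels of rational functions. The proof resembles an alignment technique from the model checking of asynchronous hyperproperties: from any automaton for the relation, we extract a clock on pointed words under which the offset between the two heads is bounded. The construction is effective and at most doubly exponential. It follows that inclusion and equality of rational equivalences, and more generally of difunctional rational relations, are decidable in exponential space, and that every monoid with a rational word problem is a rational monoid.

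## 1 Introduction

Rational relations [1, 10, 20] are the basic finite-state model for comparing words asynchronously. They are recognized by *transducers*, whose two heads move from left to right at independent speeds. Many rational relations of interest are equivalences. Examples are similarity relations for string matching [16], word problems of semigroups [18], and indistinguishability relations of agents who cannot count the steps of a system [5]. Such a relation is usually handled through normal forms. For stuttering equivalence, for instance, one collapses each block of equal letters, and the resulting words form a regular language that meets every class exactly once.

Johnson [15] asked whether *every* rational equivalence has such a regular cross-section. By Eilenberg's cross-section theorem [9], this amounts to asking whether every rational equivalence has the form $\{(u,v)\mid f(u)=f(v)\}$ for a rational function $f$. It is the one case left open in Johnson's classification of rational equivalences [16]. The uniformization theorem for rational relations [9, 20] does not give an answer, since it may select different representatives for different words of one class.

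Positive answers are known under additional hypotheses. Johnson [15] obtained them for deterministic transducers, for one-letter alphabets, and for relations of bounded separability, and he reduced the general problem to relations with finite classes. For synchronous relations [13], one can take the least word of each class in length-lexicographic order. In general, however, neither the shortest words nor the lexicographically least words form a regular language [15]. More recent work asks when a synchronous equivalence is induced by a sequential observer [2, 12]. To the best of our knowledge, the general question has remained open.

The question has an algorithmic side. Inclusion and equality of rational relations are undecidable [11]. Equality is decidable for functional [3, 21], finite-valued [8], and deterministic [14] transducers, but a rational equivalence need not belong to any of these classes.

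A related difficulty has been overcome for temporal logics of hyperproperties. Building on [6], Bombardelli, Bozzelli, Sánchez and Tonetta [4] prove that model checking is decidable for a logic that compares *pointed* traces up to stuttering. They annotate traces with finite information about their past and future, and measure time on their stutter-free versions. On this time scale the offsets between pointed traces do not change, so the traces can be padded, aligned, and read in lockstep. In their setting, the appropriate notion of stuttering is supplied by the formula.

**Our contribution.** We answer Johnson's question positively by a method that resembles that of [4] and applies to an arbitrary rational equivalence, where no notion of stuttering is given. We define the *clock* of a pointed word as the earliest position with which an accepting run can match its distinguished position. The clock depends only on the past and on finite information about the future. Symmetry and transitivity force the two clocks to stay within a constant of each other along *every* accepting run. As a result, suitably reduced and annotated words can be compared in lockstep up to their first difference, and this suffices to select one word per class.

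The clock and the bound on its offset are the new ingredients. The reduction to finite classes is Johnson's [15], and we reprove it in the form we need. Look-ahead annotations go back to [10], lexicographic selection is a classical way to obtain cross-sections [20], and the synchronous simulation of heads at bounded distance is standard [13].

The construction gives an automaton of doubly exponential size. We deduce that inclusion of an arbitrary rational relation in a rational equivalence is in EXPSPACE. This extends to difunctional relations, which generalize both equivalences and functions. We also obtain normal forms in linear time for each fixed rational equivalence, improving the quadratic bound of [16]. Finally, the monoids with a rational word problem [18] turn out to be exactly the rational monoids of Sakarovitch [19]. The size and space estimates are detailed in the Appendix.

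## 2 Background

We fix a nonempty finite alphabet $\Sigma$. A word $u\in\Sigma^*$ has letters $u(0),\ldots,u(|u|-1)$. For $0\le i\le|u|$, we write $u_{<i}$ for the prefix of length $i$ and $u_{\ge i}$ for the remaining suffix, and we call $(u,i)$ a *pointed word*. Intervals are intervals of integers.

Relations are composed from left to right: $RR'$ consists of the pairs $(u,w)$ such that $u\,R\,v$ and $v\,R'\,w$ for some $v$. The domain of $R$ is $\mathrm{Dom}(R)$, and $\mathrm{Id}$ is the identity on $\Sigma^*$. We abbreviate nondeterministic and deterministic finite automata by NFA and DFA.

**Transducers.** A *transducer* is a tuple $\mathcal T=\langle Q,Q_0,\Delta,F\rangle$, where $Q$ is a finite set of states, $Q_0,F\subseteq Q$ are the initial and final states, and $\Delta$ is a set of labeled transitions between states. Each transition is either a *left move*, labeled $(a,\varepsilon)$, or a *right move*, labeled $(\varepsilon,a)$, where $a\in\Sigma$. The label of a path is the componentwise concatenation of the labels of its moves. Its two components are the *left label* and the *right label*.

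An *accepting run on $(u,v)$* is a path from $Q_0$ to $F$ with label $(u,v)$. It *visits* $(i,j)$ if one of its prefixes has exactly $i$ left moves and $j$ right moves. The transducer *realizes* the set of pairs on which it has an accepting run, and the relations so obtained are *rational*. Transducers with arbitrary pairs of words as labels can be put in this form in polynomial time. A *rational function* is a partial function whose graph is rational.

We use the following standard facts [1, 20]. Rational relations are closed under inverse, union, composition, and intersection with $K\times L$ for languages $K,L$ given by NFA, all by polynomial constructions. Their domains are regular. Both $\mathrm{Id}$ and its complement are rational.

**Rational equivalences.** A *rational equivalence* is a symmetric and transitive rational relation $E$. It is an equivalence relation on $\mathrm{Dom}(E)$, which we do not require to be all of $\Sigma^*$. A *cross-section* of $E$ is a subset of $\mathrm{Dom}(E)$ that contains exactly one word of each class. The *kernel* of a partial function $f$ is $\{(u,v)\mid f(u)=f(v)\}$. Here and below, such an equation requires both sides to be defined.

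A relation $P$ is *difunctional* if $PP^{-1}P\subseteq P$. Equivalences, partial functions, and inverses of partial functions are difunctional. It is undecidable whether a transducer realizes an equivalence [16]. In our algorithmic results, being an equivalence or being difunctional is therefore a promise on the input.

## 3 A Common Clock for Equivalent Words

In this section, we develop the notion of time on which the construction rests. We fix a transducer $\mathcal T=\langle Q,Q_0,\Delta,F\rangle$ with $n\geq 1$ states that realizes a rational equivalence $E$, and we put
$$C:=n^2\,4^n,\qquad D:=n\,(C+1).$$
For $u\in\mathrm{Dom}(E)$, let $\mu(u)$ be the length of a shortest word in the class of $u$.

### 3.1 Types and Clocks of Pointed Words

We first describe the information about the future that the clock needs.

**Definition 3.1 (Type).** The *type* $\tau(s)$ of a word $s$ is the set of states from which some path with left label $s$ leads to $F$.

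For $a\in\Sigma$ and $X\subseteq Q$, let $\delta_a(X)$ be the set of states from which some path with left label $a$ leads to $X$. Then $\tau(as)=\delta_a(\tau(s))$. In particular, for all words $x,s,s'$,
$$\tau(s)=\tau(s')\ \text{ implies }\ \tau(xs)=\tau(xs'). \tag{1}$$

**Definition 3.2 (Clock).** Let $(u,i)$ be a pointed word with $u\in\mathrm{Dom}(E)$. Its *clock* $\mathrm{clk}(u,i)$ is the least $j$ such that some accepting run with left label $u$ visits $(i,j)$.

The right label of the run is arbitrary, and different positions $i$ may need different runs. Note that $\mathrm{clk}(u,0)=0$.

**Lemma 3.3.** *Let $(u,i)$ and $(u',i)$ be pointed words with $u,u'\in\mathrm{Dom}(E)$.*

1. *If $u_{<i}=u'_{<i}$ and $\tau(u_{\ge i})=\tau(u'_{\ge i})$, then $\mathrm{clk}(u,i)=\mathrm{clk}(u',i)$.*
2. *$\mathrm{clk}(u,i)\le\mu(u)\le \mathrm{clk}(u,i)+(n-1)(|u|-i+1)$.*

*Proof.* An accepting run with left label $u$ that visits $(i,j)$ splits at some state $q$ into two paths. The first has label $(u_{<i},p)$ with $|p|=j$. The second has left label $u_{\ge i}$ and ends in $F$, so $q\in\tau(u_{\ge i})$. Conversely, any two such paths can be concatenated. Hence $\mathrm{clk}(u,i)$ is the least length of the right label of a path from $Q_0$ to $\tau(u_{\ge i})$ with left label $u_{<i}$. This proves Property 1.

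For Property 2, let $v$ be a shortest word in the class of $u$. An accepting run on $(u,v)$ visits $(i,j)$ for some $j\le|v|$, which gives the first inequality.

For the second, take a path that attains the minimum above, and let $q\in\tau(u_{\ge i})$ be its last state. Extend it by a shortest path from $q$ to $F$ with left label $u_{\ge i}$. The extension does not contain $n$ consecutive right moves, since these would include a removable cycle. So it has at most $(n-1)(|u|-i+1)$ right moves. The right label of the whole run belongs to the class of $u$, and the inequality follows. ∎

The next result is an analogue of the constant offsets between pointed traces in [4]. By Lemma 3.3, near the end of a word the clock is close to $\mu$, which is an invariant of the class. We show that any point of a run can be brought near the end of both words without changing either clock.

**Theorem 3.4 (Bounded offset).** *If an accepting run on $(u,v)$ visits $(i,j)$, then*
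$$|\mathrm{clk}(u,i)-\mathrm{clk}(v,j)|\le C.$$

*Proof.* Let $\pi$ be the prefix of the run with label $(u_{<i},v_{<j})$, and let $q$ be its last state. Consider the paths from $q$ to $F$ whose label $(s,t)$ satisfies
$$\tau(s)=\tau(u_{\ge i})\quad\text{and}\quad\tau(t)=\tau(v_{\ge j}). \tag{2}$$
Here the same map $\tau$ of Definition 3.1 is applied to both components. The remainder of the given run is such a path. Let $\rho$ be a shortest one, and let $(s,t)$ be its label.

*Claim.* The path $\rho$ has fewer than $n4^n$ moves.

Associate with each suffix of $\rho$, including the empty one, the triple formed by its first state, the type of its left label, and the type of its right label. There are at most $n4^n$ triples. If the claim fails, then $\rho=\rho_1\rho_2\rho_3$, where $\rho_2$ is nonempty and the suffixes $\rho_2\rho_3$ and $\rho_3$ have the same triple. Then $\rho_1\rho_3$ is a shorter path from $q$ to $F$, and by (1) its label still satisfies (2). This contradiction proves the claim.

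Put $u':=u_{<i}\,s$ and $v':=v_{<j}\,t$. The path $\pi\rho$ is an accepting run on $(u',v')$. Since $E$ is symmetric and transitive, $u'$ and $v'$ belong to $\mathrm{Dom}(E)$ and have the same class. Let $\ell:=\mu(u')=\mu(v')$.

By the Claim, $|s|+1$ and $|t|+1$ are at most $n4^n$. By Lemma 3.3(2), both $\mathrm{clk}(u',i)$ and $\mathrm{clk}(v',j)$ therefore lie in $[\ell-C,\ell]$. By (2) and Lemma 3.3(1), these two numbers are $\mathrm{clk}(u,i)$ and $\mathrm{clk}(v,j)$. ∎

### 3.2 Stutter-Free and Annotated Words

The clock may stand still along an arbitrarily long factor. We now restrict attention to words in which this does not happen.

**Definition 3.5 (Stutter-free word).** A word $u\in\mathrm{Dom}(E)$ is *stutter-free* (for $\mathcal T$) if no accepting run with left label $u$ contains $n$ consecutive left moves. We denote the set of these words by $\mathrm{SF}$.

The first two properties below are a version of Johnson's reduction to finite classes [15].

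**Lemma 3.6.** *The following hold.*

1. *Every class of $E$ contains at least one and only finitely many stutter-free words.*
2. *One can construct a DFA for $\mathrm{SF}$ with $2^{O(n^2)}$ states.*
3. *If $u\in\mathrm{SF}$ and $0\le i\le i'\le|u|$, then $i'-i\le(n-1)\bigl(\mathrm{clk}(u,i')-\mathrm{clk}(u,i)+1\bigr)$.*

*Proof.* For Property 1, suppose that an accepting run on $(u,v)$ has $n$ consecutive left moves. Removing a cycle among them gives a shorter word $u'$ with $u'\,E\,v$, and hence $u'\,E\,u$. So the shortest words of a class are stutter-free. Now fix a word $v$ of the class. Every stutter-free word $u$ of the class has an accepting run on $(u,v)$, and thus $|u|\le(n-1)(|v|+1)$.

For Property 2, treating right moves as silent gives an NFA for $\mathrm{Dom}(E)$ with $n$ states. Add a counter of consecutive left moves that is frozen once it reaches $n$, and require the value $n$ for acceptance. This gives an NFA for $\mathrm{Dom}(E)\setminus\mathrm{SF}$ with $n(n+1)$ states. It remains to determinize both automata and take the difference.

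For Property 3, let $j':=\mathrm{clk}(u,i')$, and take an accepting run with left label $u$ that visits $(i',j')$. At or before that point, it visits $(i,j)$ for some $j$, and $\mathrm{clk}(u,i)\le j\le j'$. Between the two visits there are $i'-i$ left moves and $j'-j$ right moves. As $u$ is stutter-free, $i'-i\le(n-1)(j'-j+1)$, and the property follows. ∎

Let $\Gamma:=\Sigma\times2^Q$. The *annotation* of a word $u$ is the word $\mathrm{ann}(u)\in\Gamma^*$ of length $|u|$ given by
$$\mathrm{ann}(u)(i):=\bigl(u(i),\ \tau(u_{\ge i+1})\bigr).$$
On a common prefix of two annotations, the bound on clocks becomes a bound on positions.

**Proposition 3.7.** *Let $u\in\mathrm{SF}$, and suppose that an accepting run on $(u,v)$ visits $(i,j)$. If $\mathrm{ann}(u)$ and $\mathrm{ann}(v)$ have a common prefix of length $j$, then $|i-j|<D$.*

*Proof.* We first observe that $\mathrm{clk}(v,j)=\mathrm{clk}(u,j)$. If $j=0$, both are $0$. Otherwise, the hypothesis gives $u_{<j}=v_{<j}$ and $\tau(u_{\ge j})=\tau(v_{\ge j})$, and Lemma 3.3(1) applies. Theorem 3.4 now yields $|\mathrm{clk}(u,i)-\mathrm{clk}(u,j)|\le C$. By Lemma 3.6(3), $|i-j|\le(n-1)(C+1)<D$. ∎

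### 3.3 Examples

We illustrate the clock and the role of annotations.

**Stuttering equivalence.** Let $E$ relate two words if they become equal when each maximal block of equal letters is collapsed to one letter. Then $\mu(u)$ is the number of blocks of $u$. Take any transducer for $E$, and fix one word of each type that occurs. Replacing $u_{\ge i}$ by the fixed word of its type and applying Lemma 3.3, we see that $\mathrm{clk}(u,i)$ is within a constant of the number of blocks of $u_{<i}$. Thus the clock recovers the time scale of the stutter factorizations in [4, 6].

**Failure of the plain lexicographic order.** The following example exhibits a phenomenon observed in [15]. For $x\in\{a,b\}^*$, let $h(x)$ be obtained by replacing each $b$ with $ab$ and then prefixing one $b$. The map $h$ is rational and injective, so the sets $\{xc,\,h(x)d\}$ are the classes of a rational equivalence over $\{a,b,c,d\}$.

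Let $z_k:=b\cdot ab\cdot a^2b\cdots a^{k-1}b$. For $x=z_k\,a^mb$ we have $h(x)=z_k\,a^kb\,a^{m+1}b$. If $a<b$, then $xc$ is the lexicographically smaller word of its class when $m>k$, and the larger one when $m<k$. So the language of least words has pairwise distinct residuals by $z_2,z_4,z_6,\ldots$, and it is not regular. In the natural transducer, the two heads drift apart while the words still agree. Proposition 3.7 excludes such drift for annotated stutter-free words.

## 4 Regular Cross-Sections and Decidability of Inclusion

In this section, we first prove the main theorem. We then derive its consequences for expressiveness and for the inclusion problem.

**Theorem 4.1.** *Every rational equivalence has a regular cross-section. Given a transducer for the equivalence, one can construct an NFA of doubly exponential size for a cross-section, using exponential work space.*

*Proof.* We keep the notation of Section 3. Fix a linear order $<$ on $\Gamma$, and order $\Gamma^*$ lexicographically, with a word smaller than its proper extensions. Write $v\prec u$ if $\mathrm{ann}(v)$ is smaller than $\mathrm{ann}(u)$. Since $\mathrm{ann}$ is injective, $\prec$ is a strict linear order on $\Sigma^*$. Define
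$$S:=\{u\in\mathrm{SF}\mid\text{there is no }v\in\mathrm{SF}\text{ with }u\,E\,v\text{ and }v\prec u\}.$$
By Lemma 3.6(1), $S$ is a cross-section of $E$. We show that it is regular.

*A transducer for annotated words.* A nonempty word $(a_0,X_0)\cdots(a_{\ell-1},X_{\ell-1})$ is an annotation if and only if $X_{\ell-1}=\tau(\varepsilon)$ and $X_{i-1}=\delta_{a_i}(X_i)$ for all $0<i<\ell$. Together with Lemma 3.6(2), this gives a DFA $\mathcal A$ for $\mathrm{ann}(\mathrm{SF})$ with $2^{O(n^2)}$ states.

Run $\mathcal T$ on the first components of the letters, and run a copy of $\mathcal A$ on each side. The resulting transducer $\mathcal T'$ has $m=2^{O(n^2)}$ states and realizes
$$\{(\mathrm{ann}(u),\mathrm{ann}(v))\mid u,v\in\mathrm{SF}\text{ and }u\,E\,v\}.$$
Each accepting run of $\mathcal T'$ on $(\mathrm{ann}(u),\mathrm{ann}(v))$ projects to an accepting run of $\mathcal T$ on $(u,v)$ that visits the same pairs.

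*Alignment by padding.* Let $\#\notin\Gamma$. For $x\in\Gamma^*$, put $x(h):=\#$ for every integer $h$ outside $[0,|x|-1]$. A *window* is a map $W:[-D,D]\to\Gamma\cup\{\#\}$. The *alignment* of $x$ is the sequence of windows
$$\mathrm{al}(x):=W_0\,W_1\cdots W_{|x|},\qquad\text{where } W_i(d):=x(i+d).$$
In other words, $\mathrm{al}(x)$ stacks one padded and shifted copy of $x$ for each offset in $[-D,D]$.

*Lockstep comparison.* We define an NFA $\mathcal N$ over the alphabet of windows. It has a single final state $\mathit{acc}$, with no outgoing transitions. Its other states are the pairs $(r,d)$, where $r$ is a state of $\mathcal T'$ and $d\in[-D,D]\cup\{\star\}$. A number $d$ records the offset between the heads, and $\star$ records that the right word has been found to be smaller. The initial states are the pairs $(r,0)$ with $r$ initial.

Under a window $W$, a right move of $\mathcal T'$ from $r$ to $r'$ that reads $b\in\Gamma$ permits the following *right steps*:

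- **(R1)** from $(r,d)$ to $(r',d+1)$, if $d\in[-D,D-1]$ and $b=W(d)$;
- **(R2)** from $(r,d)$ to $(r',\star)$, if $d\in[-D,D]$, $W(d)\ne\#$, and $b<W(d)$;
- **(R3)** from $(r,\star)$ to $(r',\star)$.

A left move from $r$ to $r'$ that reads $W(0)$ permits a *left step* from $(r,d)$ to $(r',d-1)$ for each $d\in[-D+1,D]$, and from $(r,\star)$ to $(r',\star)$.

A transition of $\mathcal N$ on $W$ starts with any number of right steps under $W$. If $W(0)\ne\#$, it ends with one left step. If $W(0)=\#$, it ends by moving to $\mathit{acc}$, which is allowed from $(r,d)$ when $r$ is final and $d$ is negative or $\star$.

*Claim.* Let $u\in\mathrm{SF}$ and $x=\mathrm{ann}(u)$. Then $\mathcal N$ accepts $\mathrm{al}(x)$ if and only if $u\notin S$.

Assume that $\mathcal N$ accepts $\mathrm{al}(x)$. The simulated moves form an accepting run of $\mathcal T'$ on some pair $(x,y)$. Hence $y=\mathrm{ann}(v)$ for some $v\in\mathrm{SF}$ with $u\,E\,v$. After $i$ left steps and $j$ right steps, the current window is $W_i$. By induction on the number of steps, as long as $d\neq\star$ we have $d=j-i$, so that $W_i(d)=x(j)$, and the words $x$ and $y$ have a common prefix of length $j$.

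If (R2) is used, it is therefore used at the first difference $j$ of the two words, and $y(j)<x(j)$. If it is not used, then $y$ is a prefix of $x$. This prefix is proper because the final offset $|y|-|x|$ is negative. In both cases $v\prec u$, so $u\notin S$.

Conversely, let $v\in\mathrm{SF}$ satisfy $u\,E\,v$ and $v\prec u$. Put $y:=\mathrm{ann}(v)$, and let $k$ be the length of the longest common prefix of $x$ and $y$. Either $k=|y|<|x|$, or $k<\min(|x|,|y|)$ and $y(k)<x(k)$. Take any accepting run of $\mathcal T'$ on $(x,y)$. By Proposition 3.7, every pair $(i,j)$ that it visits with $j\le k$ satisfies $|j-i|<D$.

Hence $\mathcal N$ can simulate the run without exceeding the range of offsets. It uses (R1) for the letters $y(0),\ldots,y(k-1)$, then (R2) for $y(k)$ if $k<|y|$, and (R3) for all later letters. The simulation ends in a final state of $\mathcal T'$, either with $\star$ or with the negative offset $|y|-|x|$. So $\mathcal N$ accepts, and the Claim holds.

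By the Claim, $S$ consists of the words $u\in\mathrm{SF}$ such that $\mathcal N$ rejects $\mathrm{al}(\mathrm{ann}(u))$. An NFA reading $u$ can guess these windows one at a time, verify the guess, and run the subset construction of $\mathcal N$ on them. Thus $S$ is regular. This NFA and the bounds are given explicitly in Appendix A.1. ∎

**Expressiveness.** Theorem 4.1 describes rational equivalences, and difunctional rational relations, in terms of functions.

**Theorem 4.2.** *The following hold, and all the constructions are effective.*

1. *A relation is a rational equivalence if and only if it is the kernel of a rational function $f$. One can require that $f(u)$ belong to the class of $u$.*
2. *A relation $P$ is rational and difunctional if and only if $P=\{(u,v)\mid f(u)=g(v)\}$ for some rational functions $f$ and $g$.*
3. *The complement of a difunctional rational relation, in particular of a rational equivalence, is rational.*

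*Proof.* For rational functions $f$ and $g$, the relation $\{(u,v)\mid f(u)=g(v)\}=fg^{-1}$ is rational and difunctional. It is symmetric and transitive when $f=g$. This gives the implications from right to left in Properties 1 and 2.

If $S$ is a regular cross-section of a rational equivalence $E$, then $f:=E\cap(\Sigma^*\times S)$ is a rational function that maps each word to the representative of its class. This proves Property 1.

Now let $P$ be rational and difunctional. The rational relation $E:=PP^{-1}$ is symmetric and satisfies $EP\subseteq P$, so it is transitive. Its domain is $\mathrm{Dom}(P)$. Let $S$ be a regular cross-section of $E$, and put
$$f:=E\cap(\Sigma^*\times S),\qquad g:=P^{-1}\cap(\Sigma^*\times S). \tag{3}$$
The relation $g$ is a function, since two words of $S$ with a common $P$-image are $E$-equivalent and hence equal. If $u\,P\,v$, then $f(u)\,E\,u\,P\,v$, so $f(u)\,P\,v$ and $g(v)=f(u)$. Conversely, if $f(u)=g(v)=x$, then $u\,E\,x\,P\,v$, so $u\,P\,v$. This proves Property 2.

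For Property 3, a pair $(u,v)$ lies outside $P$ exactly when $f(u)$ is undefined, or $g(v)$ is undefined, or $(u,v)\in fNg^{-1}$, where $N$ is the complement of $\mathrm{Id}$. Each of the three conditions defines a rational relation. ∎

A fixed rational function can be evaluated by one right-to-left and one left-to-right deterministic pass [10]. So, for every fixed rational equivalence, normal forms can be computed and equivalence can be tested in linear time.

We next consider finitely generated monoids. A monoid $M$ has a *rational word problem* [18] if the kernel of some surjective morphism $\eta:\Sigma^*\to M$, with $\Sigma$ finite, is rational. It is a *rational monoid* [19] if, for some such $\eta$, there is a rational function $f$ with the same kernel as $\eta$ such that $\eta(f(u))=\eta(u)$ for all $u$. Applying Theorem 4.2(1) to the kernel of $\eta$ gives the following.

**Corollary 4.3.** *A monoid has a rational word problem if and only if it is a rational monoid.*

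**Remark 4.4.** Two standard examples show the limits of Theorem 4.1. On infinite binary words, equality from some position onwards is recognized by a synchronous Büchi automaton. Its cross-sections are not measurable, by Vitali's argument, and so they are not $\omega$-regular. On finite binary words, a pushdown transducer can relate each word to itself and to its reversal. A cross-section of this equivalence meets its own reversal exactly in the palindromes, and so it is not regular.

**The inclusion problem.** We finally turn to the comparison of two transducers.

**Theorem 4.5.** *Given transducers for an arbitrary rational relation $R$ and a difunctional rational relation $P$, deciding whether $R\subseteq P$ is in EXPSPACE. In particular, inclusion and equality of rational equivalences are in EXPSPACE. Both problems are PSPACE-hard.*

*Proof.* Let $f$ and $g$ be as in (3). Their domains are $\mathrm{Dom}(P)$ and $\mathrm{Dom}(P^{-1})$, respectively. Thus $R\subseteq P$ holds if and only if
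$$\mathrm{Dom}(R)\subseteq\mathrm{Dom}(P),\qquad \mathrm{Dom}(R^{-1})\subseteq\mathrm{Dom}(P^{-1}),\qquad f^{-1}Rg\subseteq\mathrm{Id}.$$
The first two conditions are inclusions between NFA, and can be checked in polynomial space. The third can be checked in exponential space, as shown in Appendix A.2.

For the lower bound, let $K$ be the language of an NFA. Then $\mathrm{Id}\cup(K\times K)$ is a rational equivalence. It contains, or equivalently equals, the equivalence $\Sigma^*\times\Sigma^*$ if and only if $K=\Sigma^*$. The latter problem is PSPACE-hard [17]. ∎

As an application, let $L$ be the regular set of finite traces of a system, and let $E_{\mathit{in}}$ and $E_{\mathit{out}}$ be rational equivalences describing which inputs and outputs an observer cannot distinguish. Observational determinism is the inclusion $E_{\mathit{in}}\cap(L\times L)\subseteq E_{\mathit{out}}$. By Theorem 4.5, it is decidable without any assumption on how the two relations align their arguments.

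## 5 Conclusion

We have proved that every rational equivalence has a regular cross-section, and hence is the kernel of a rational function. The proof shows that a time scale like that of the alignment method of [4] can be recovered from any transducer for the equivalence. The construction is effective and yields decision procedures for inclusion and equality, also for difunctional relations.

The exact complexity of these problems, between PSPACE and EXPSPACE, remains open. We also do not know whether a singly exponential NFA for a cross-section always exists. A further question is whether the equivalence induced by a rational preorder must have a regular cross-section. Our proof of Theorem 3.4 uses symmetry and does not cover that case.

## References

[1] J. Berstel. *Transductions and Context-Free Languages*. Teubner, 1979.

[2] D. Berwanger and L. Doyen. Observation and distinction. Representing information in infinite games. In *Proc. 37th STACS*, LIPIcs 154, 2020.

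[3] M. Blattner and T. Head. Single-valued a-transducers. *J. Comput. Syst. Sci.*, 15(3):310–327, 1977.

[4] A. Bombardelli, L. Bozzelli, C. Sánchez, and S. Tonetta. Unifying asynchronous logics for hyperproperties. In *Proc. 44th FSTTCS*, LIPIcs 323, 2024. arXiv:2404.16778.

[5] L. Bozzelli, B. Maubert, and S. Pinchinat. Uniform strategies, rational relations and jumping automata. *Inf. Comput.*, 242:80–107, 2015.

[6] L. Bozzelli, A. Peron, and C. Sánchez. Asynchronous extensions of HyperLTL. In *Proc. 36th LICS*, pages 1–13. IEEE, 2021.

[7] D. Chistikov, W. Czerwiński, P. Hofman, M. Pilipczuk, and M. Wehar. Shortest paths in one-counter systems. *Log. Methods Comput. Sci.*, 15(1), 2019.

[8] K. Culik II and J. Karhumäki. The equivalence of finite valued transducers (on HDT0L languages) is decidable. *Theor. Comput. Sci.*, 47:71–84, 1986.

[9] S. Eilenberg. *Automata, Languages, and Machines, Volume A*. Academic Press, 1974.

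[10] C. C. Elgot and J. E. Mezei. On relations defined by generalized finite automata. *IBM J. Res. Dev.*, 9(1):47–68, 1965.

[11] P. C. Fischer and A. L. Rosenberg. Multitape one-way nonwriting automata. *J. Comput. Syst. Sci.*, 2(1):88–101, 1968.

[12] P. Fournier and N. Lhote. Equivalence kernels of sequential functions and sequential observation synthesis. arXiv preprint, 2019.

[13] C. Frougny and J. Sakarovitch. Synchronized rational relations of finite and infinite words. *Theor. Comput. Sci.*, 108(1):45–82, 1993.

[14] T. Harju and J. Karhumäki. The equivalence problem of multitape finite automata. *Theor. Comput. Sci.*, 78(2):347–355, 1991.

[15] J. H. Johnson. Do rational equivalence relations have regular cross-sections? In *Proc. 12th ICALP*, LNCS 194, pages 300–309. Springer, 1985.

[16] J. H. Johnson. Rational equivalence relations. *Theor. Comput. Sci.*, 47:39–60, 1986.

[17] A. R. Meyer and L. J. Stockmeyer. The equivalence problem for regular expressions with squaring requires exponential space. In *Proc. 13th SWAT*, pages 125–129. IEEE, 1972.

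[18] M. Neunhöffer, M. Pfeiffer, and N. Ruškuc. Deciding word problems of semigroups using finite state automata. arXiv:1206.1714, 2012.

[19] J. Sakarovitch. Easy multiplications I. The realm of Kleene's theorem. *Inf. Comput.*, 74(3):173–197, 1987.

[20] J. Sakarovitch. *Elements of Automata Theory*. Cambridge University Press, 2009.

[21] M. P. Schützenberger. Sur les relations rationnelles. In *Automata Theory and Formal Languages*, LNCS 33, pages 209–213. Springer, 1975.

## A Proofs from Section 4

### A.1 The automaton and the bounds of Theorem 4.1

We define an NFA $\mathcal S$ over $\Sigma$. Its states are the triples $(W,p,Y)$, where $W$ is a window, $p$ is a state of $\mathcal A$, and $Y$ is a set of states of $\mathcal N$. Write $\mathcal N(Y,W)$ for the set of states that $\mathcal N$ reaches from $Y$ by one transition on $W$.

- A state $(W,p,Y)$ is initial if $W(d)=\#$ for all $d<0$, $p$ is the initial state of $\mathcal A$, and $Y$ is the set of initial states of $\mathcal N$.
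- There is a transition on $a\in\Sigma$ from $(W,p,Y)$ to $(W',p',Y')$ if all of the following hold:
  - $W(0)$ is a letter of $\Gamma$ with first component $a$;
  - $W'(d)=W(d+1)$ for all $d\in[-D,D-1]$;
  - $p'$ is the successor of $p$ on $W(0)$, and $Y'=\mathcal N(Y,W)$.
- A state $(W,p,Y)$ is final if $W(d)=\#$ for all $d\ge0$, $p$ is final in $\mathcal A$, and $\mathit{acc}\notin\mathcal N(Y,W)$.

*Claim.* The automaton $\mathcal S$ accepts $S$.

Consider an accepting run on a word $u$ of length $\ell$, with windows $W_0,\ldots,W_\ell$. Put $x:=W_0(0)\cdots W_{\ell-1}(0)$. The word $x$ projects to $u$ and is accepted by $\mathcal A$, so $u\in\mathrm{SF}$ and $x=\mathrm{ann}(u)$. The condition on consecutive windows, together with the initial and final conditions, gives
$$W_i(d)=\begin{cases}W_0(i+d)=\# & \text{if } i+d<0,\\ W_{i+d}(0)=x(i+d) & \text{if } 0\le i+d<\ell,\\ W_\ell(i+d-\ell)=\# & \text{if } i+d\ge\ell.\end{cases}$$
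Hence $W_0\cdots W_\ell=\mathrm{al}(x)$. The third components and the final condition show that $\mathcal N$ rejects this word, so $u\in S$. Conversely, for $u\in S$, the windows of $\mathrm{al}(\mathrm{ann}(u))$ determine an accepting run of $\mathcal S$ on $u$. This proves the Claim.

There are $(|\Sigma|2^n+1)^{2D+1}$ windows, $\mathcal A$ has $2^{O(n^2)}$ states, and $\mathcal N$ has $m(2D+2)+1$ states. Since $D=2^{O(n)}$ and $m=2^{O(n^2)}$, a state of $\mathcal S$ can be written with exponentially many bits. So $\mathcal S$ has doubly exponential size.

The set $\mathcal N(Y,W)$ is computed by a reachability search in a graph of exponential size. Thus the initial states, the final states, and the transitions of $\mathcal S$ can be recognized in exponential time. By enumerating all pairs of states, one can output $\mathcal S$ using exponential work space. ∎

### A.2 The upper bound of Theorem 4.5

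With $E=PP^{-1}$ and $S$ as in (3), we have
$$f^{-1}Rg=(S\times S)\cap ERP^{-1}.$$
The relations $E$ and $ERP^{-1}$ have transducers of polynomial size. Taking the product of the latter with two copies of $\mathcal S$ gives a transducer $\mathcal Z$ for $f^{-1}Rg$. By Appendix A.1, $\mathcal Z$ has doubly exponential size and can be output using exponential work space.

We test whether $\mathcal Z$ accepts a pair $(x,y)$ with $x\ne y$ by the usual counter argument. Append an end marker to both words. They are different exactly when there are positions $i$ in the first and $j$ in the second that carry different symbols and satisfy $i=j$.

A one-counter automaton with zero tests can simulate a run of $\mathcal Z$, guess the two positions, and remember the two symbols. It increments the counter for each left move before position $i$, and decrements it for each right move before position $j$, keeping the sign in its state. It accepts if the run is accepting, the symbols differ, and the counter is zero. This automaton can be constructed from $\mathcal Z$ in logarithmic space.

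In a one-counter automaton, shortest computations between configurations with counter zero have length at most quadratic in the number of states [7]. The test can therefore be done in nondeterministic space $O(\log|\mathcal Z|)$, and by Savitch's theorem in deterministic space $O(\log^2|\mathcal Z|)$. Recomputing the symbols of $\mathcal Z$ whenever they are needed, we obtain an algorithm that uses space exponential in the size of the original input. ∎
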